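# Regularity for minimal graphs in the Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizers of the non-parametric area functional in the Heisenberg group $\mathbb H^n$, $n\ge2$, have locally Lipschitz gradient and are smooth outside the characteristic set. The interior $C^{1,1}$ estimate is optimal.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Smoothness near flat points. 4. Lipschitz continuity of the gradient. 5. The Dirichlet problem. 6. Appendix.

## 1. Introduction

We are concerned with area minimizing graphs in the Heisenberg group $\mathbb H^n=\mathbb R^{2n}\times\mathbb R$, that is, with the variational integral
$$A(u;\Omega)=\int_\Omega|\mathcal Du|,\qquad \mathcal Du=Du-\tfrac12Jz. \tag{1.1}$$
Here $\Omega\subset\mathbb R^{2n}$ is a domain, and $J(z',z'')=(-z'',z')$ for $z',z''\in\mathbb R^n$. The vector $\mathcal Du$ is the horizontal gradient of $u(z)-t$, and $A$ is the horizontal area of the graph $t=u(z)$.

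The functional has linear growth, so it is defined on $BV(\Omega)$. We call $u\in BV_{\rm loc}(\Omega)$ a *local minimizer* if $A(u;\Omega')\le A(v;\Omega')$ whenever $v-u$ has compact support in $\Omega'\Subset\Omega$. The Euler–Lagrange equation is
$$\operatorname{div}\frac{\mathcal Du}{|\mathcal Du|}=0. \tag{1.2}$$
It degenerates at every point, in the direction of $\mathcal Du$, and it is singular on the *characteristic set* $\{\mathcal Du=0\}$.

For integrals of $p$-growth in the horizontal gradient with $1<p<\infty$, the interior theory is understood. Zhong [Z] proved that minimizers in $\mathbb H^n$ are Lipschitz, and that their horizontal gradient is Hölder continuous when $p\ge2$. Mukherjee and Zhong [MZ] removed the last restriction, and Citti and Mukherjee [CM] treated vector fields of step two. The case $p=1$, to which (1.1) belongs, is excluded from these works.

The study of (1.1) was started by Pauls [P] and by Cheng, Hwang, Malchiodi and Yang [CHMY]. Lipschitz minimizers exist for special domains or boundary values [CHY, PSTV]. In those results the gradient bound comes from barriers at the boundary. For general data, Serra Cassano and Vittone [SV] obtained minimizers in $BV$ and proved that they are locally bounded. When $n=1$, continuity fails. For any nondecreasing $g$, the function $z_1z_2/2+g(z_1)$ is a local minimizer in $\{z_2>0\}$, because $\mathcal Du$ has constant direction there. See also [R, SV].

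For $n\ge2$, Capogna, Citti and Manfredini [CCM] proved the smoothness of Euclidean Lipschitz intrinsic graphs that are limits of Riemannian minimal graphs. Such surfaces have no characteristic points. Monti [M] and Monti and Vittone [MV] carried out the first steps of De Giorgi's scheme for perimeter minimizers. Chen, Kao and Lien [CKL] have recently determined the isoperimetric sets. As far as we know, it has remained open whether local minimizers of (1.1) are even continuous for $n\ge2$.

In Euclidean space, the estimate of Bombieri, De Giorgi and Miranda [BDM] shows that minimal graphs are regular in the interior, whatever the boundary values. Our main result is a counterpart in $\mathbb H^n$, valid also at characteristic points. We write $\mathbb D_r(z_0)$ for Euclidean balls in $\mathbb R^{2n}$.

**Theorem 1.1.** *Let $n\ge2$ and let $u\in BV_{\rm loc}(\Omega)$ be a local minimizer of (1.1). Then $u\in C^{1,1}_{\rm loc}(\Omega)$. The characteristic set is closed and has measure zero, and in its complement $u$ is a $C^\infty$ solution of (1.2). Moreover, if $\mathbb D_{2r}(z_0)\Subset\Omega$ and the oscillation of $u-\frac12\langle Jz_0,z\rangle$ on $\mathbb D_{2r}(z_0)$ is at most $Mr^2$, then*
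$$\frac1r\sup_{\mathbb D_r(z_0)}|\mathcal Du|+\|D^2u\|_{L^\infty(\mathbb D_r(z_0))}\le c(n,M). \tag{1.3}$$

**Corollary 1.1.** *Let $n\ge2$, let $\Omega$ be a bounded Lipschitz domain, and let $g\in L^1(\partial\Omega)$. Every minimizer in $BV(\Omega)$ of*
$$I_g(u)=A(u;\Omega)+\int_{\partial\Omega}|u-g|$$
*belongs to $C^{1,1}_{\rm loc}(\Omega)$, and any two minimizers differ by a constant.*

Second, we show that estimate (1.3) cannot be improved.

**Theorem 1.2.** *Let $n\ge2$. The Hessians of the local minimizers in $\mathbb D_1(0)$ with $|u|\le1$ have no common modulus of continuity in any neighborhood of the origin.*

We do not decide whether an individual minimizer can fail to be $C^2$. The constant in (1.3) is obtained by compactness and is not explicit.

Let us describe the proof of Theorem 1.1. It compares two quantities on the graph. One is $\alpha=1/|\mathcal Du|$, the vertical component of the normal. The other is $\rho$, the largest scale at which the graph is close to a vertical hyperplane. The theorem follows from a lower bound for the scale invariant product $\alpha\rho$.

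As in [Z], the starting point is that the vertical derivative solves a linear equation. Suppose that $\alpha\rho$ is small at some point. At scale $\rho$ the graph is then close to a cylinder over a non-flat Euclidean area minimizer, and $\alpha$ produces a positive Jacobi field on this cylinder. Such a field must decay faster than $1/|z|$. This gives our main lemma, Lemma 4.4: there is a nearby point where $\rho$ is twice as large and $\alpha\rho$ is no larger. By iteration we reach the unit scale, where a small value of $\alpha$ would force a bounded graph to contain a vertical line. The decay argument follows ideas of Simon [S2] and uses the eigenvalue estimate of Simons [Ss], extended to singular cones by Zhu [Zhu].

As a tool we need the smoothness of flat minimizers, Theorem 3.1. We know no reference in print, so we prove it in Section 3. The proof combines De Giorgi's truncations, slicing as in [MV], and improvement of flatness as in [Sa, DS].

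## 2. Preliminaries

This section contains the notation and the known results that we use. From now on $n\ge2$. Constants $c$ depend only on $n$, unless something else is indicated. Inclusions between measurable sets hold up to null sets.

### 2.1. Heisenberg group $\mathbb H^n$

The product is $(z,t)(\zeta,t')=(z+\zeta,t+t'+\frac12\langle Jz,\zeta\rangle)$. The horizontal vector fields are $X_i=\partial_{z_i}+\frac12(Jz)_i\partial_t$. We put $\mathfrak X=(X_1,\dots,X_{2n})$ and $T=\partial_t=[X_i,X_{n+i}]$. We write $B_r(x)$ for Carnot–Carathéodory balls, $z_x$ for the first component of $x$, and $r\circ(z,t)=(rz,r^2t)$.

A *similarity* is a composition of left translations, dilations and rotations $(z,t)\mapsto(Rz,t)$ with $R\in U(n)$. A *vertical half-space* is a set $\{\langle z,\nu\rangle<a\}\times\mathbb R$.

### 2.2. Perimeter minimizers

For a set $E$ of locally finite horizontal perimeter we write $\mathfrak X\chi_E=-\nu_E\,P(E;\cdot)$. The support of $P(E;\cdot)$ is denoted by $\partial E$.

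We call $E$ a *minimizer* in an open set $\mathcal O$ if $P(E;\mathcal O')\le P(E';\mathcal O')$ whenever $E\triangle E'\Subset\mathcal O'\Subset\mathcal O$. We call it a *subminimizer* if this holds for the competitors $E'\subset E$. We call $E$ *monotone* if $E\subset E+aT$ for all $a>0$. Similarities preserve these notions. We use the following facts.

**(P1)** A sequence of minimizers in a fixed open set, or in open sets exhausting $\mathbb H^n$, has a subsequence converging in $L^1_{\rm loc}$ to a minimizer. The boundaries converge locally in the Hausdorff distance. This is the usual consequence of the density estimates; see [MV].

**(P2)** At $P(E;\cdot)$-almost every point, the blow-ups of $E$ converge to a vertical half-space [FSS].

**(P3)** A local minimizer $u$ of (1.1) is locally bounded. Its subgraph $E_u=\{t<u(z)\}$ is a monotone minimizer in $\Omega\times\mathbb R$, and $P(E_u;S\times\mathbb R)=|\mathcal Du|(S)$ for Borel sets $S$. The functional $I_g$ is lower semicontinuous in $L^1$ and attains its minimum [SV].

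If a cylinder $E_0\times\mathbb R$ is a minimizer in $\mathbb H^n$, then $E_0$ minimizes the Euclidean perimeter in $\mathbb R^{2n}$. Indeed, a modification of $E_0$ over $|t|<L$ changes the perimeter by $2L$ times the Euclidean change, plus a term independent of $L$. Nontrivial Euclidean minimizers $E_0\subset\mathbb R^{2n}$ have the following properties [G, BG, S1].

**(E1)** The singular set of $\partial E_0$ has dimension at most $2n-8$, and the regular part is connected. If $E_0$ is not a half-space, then $2n\ge8$, and its tangent cones at infinity are minimizing cones that are not half-spaces.

**(E2)** If $E_0\subset E_1$ are two such minimizers and their boundaries meet, then $E_0=E_1$.

### 2.3. Intrinsic graphs

Let $\mathbb W$ be the subgroup $\{z_1=0\}$. Every point of $\mathbb H^n$ is uniquely of the form $\xi\cdot(se_1,0)$, with $\xi=(\xi_1,\xi',\tau)\in\mathbb W$. Here $s=z_1$, $\xi_1=z_{n+1}$ and $\tau=t+\frac12z_1z_{n+1}$. The coordinates $(\xi,s)$ preserve Lebesgue measure, and in them
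$$X_1=\partial_s,\qquad X_{n+1}=\partial_{\xi_1}+s\partial_\tau,\qquad T=\partial_\tau .$$
The remaining $X_i$ are the standard fields $Z_1,\dots,Z_{2n-2}$ of $\mathbb H^{n-1}$ in the variables $(\xi',\tau)$.

Since $n\ge2$, the field $\partial_\tau$ is a commutator of two of the $Z_i$. Thus $\mathbb W=\mathbb R\times\mathbb H^{n-1}$ is a Carnot group, with sub-Laplacian $\Delta_0=\partial_{\xi_1}^2+\sum Z_i^2$. Solutions of $\Delta_0h=0$ will be called harmonic. Let $\|\xi\|$ be the Korányi gauge of $\mathbb W$, and let $U_r=\{\|\xi\|<r\}$. Left translations take the form
$$(\xi_0,s_0)\cdot(\xi,s)=\big(\xi_0\cdot(\xi_1,\xi',\tau+s_0\xi_1),\,s_0+s\big). \tag{2.1}$$

For a smooth function $\psi(\xi)$ put
$$F=s-\psi(\xi),\qquad \nu_F=\frac{\mathfrak XF}{|\mathfrak XF|},\qquad \mathcal H[\psi](\xi,s)=-\sum_iX_i(\nu_F)_i .$$
Since $X_1F=1$, the field $\nu_F$ is smooth. Expanding the derivatives gives
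$$\mathcal H[\psi]=\Delta_0\psi+\mathcal R(\xi,s,D\psi,D^2\psi), \tag{2.2}$$
where $\mathcal R$ is smooth and vanishes to second order at $(s,D\psi,D^2\psi)=0$. The mean curvature of the graph $s=\psi(\xi)$ is
$$H[\psi](\xi):=\mathcal H[\psi](\xi,\psi(\xi))=\sum_i\nabla^\psi_i\Big(\frac{\nabla_i^\psi\psi}{\sqrt{1+|\nabla^\psi\psi|^2}}\Big), \tag{2.3}$$
where $\nabla^\psi=(\partial_{\xi_1}+\psi\partial_\tau,Z_1,\dots,Z_{2n-2})$.

Finally, $\mathcal P_m$ denotes the polynomials on $\mathbb W$ of homogeneous degree at most $m$, where $\tau$ has degree two. The norm $\|p\|$ of $p\in\mathcal P_m$ is the largest modulus of a coefficient.

## 3. Smoothness near flat points

We say that $E$ is *$\varepsilon$-flat* in $B_r(x)$, in the direction of a unit vector $\nu$, if within $B_r(x)$
$$\{\langle z-z_x,\nu\rangle<-\varepsilon r\}\subset E\subset\{\langle z-z_x,\nu\rangle<\varepsilon r\}.$$

**Theorem 3.1.** *There are $\varepsilon_0,c_0>0$ with the following property. Let $E$ be a minimizer in $B_1(0)$, with $0\in\partial E$, that is $\varepsilon_0$-flat there in the direction $e_1$. Then $E=\{s<\varphi(\xi)\}$ in $U_{c_0}\times(-c_0,c_0)$, where $\varphi$ is smooth, $H[\varphi]=0$, and $\|\varphi\|_{C^l(U_{c_0})}\le c(n,l)$ for all $l$.*

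The first two subsections contain the estimates, and the third the proof of the theorem. In the fourth we introduce the scale $\rho$. Monotonicity is not assumed in this section.

### 3.1. Caccioppoli type inequalities

Let $G\subset U_1$ be open and let $b$ be smooth on $G$. We denote by $N_b(f;G)$ the total variation in $G$ of the distribution $\big((\partial_{\xi_1}+b\partial_\tau)f,Z_1f,\dots,Z_{2n-2}f\big)$. The following lemma is proved in the Appendix.

**Lemma 3.1.** *Suppose that $|b|+|\partial_\tau b|\le4$, and that $f\in L^1$ has compact support in $G$. For all Euclidean translations $e\in\mathbb R^{2n}$,*
$$\|f(\cdot+e)-f\|_{L^1}\le c|e|^{1/3}N_b(f;G).$$
*In particular, $|S|^{1-\gamma}\le cN_b(\chi_S;G)$ for $S\Subset G$, where $\gamma=1/(6n)$.*

Let $\mathcal Q=G\times(-1,1)$, let $\psi$ be smooth on $G$, and let $F=s-\psi$. We identify $E$ with $E\cap\mathcal Q$, and all sets below are intersected with $\mathcal Q$. Put
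$$E_k=\{\xi\in G:(\xi,\psi(\xi)+k)\in E\},\qquad V_k=E\cap\{F>k\}.$$

The fields $X_i-(X_iF)X_1$, $i\ne1$, are orthogonal to $\nu_F$. In the coordinates $(\xi,F)$ they are tangent to the slices $\{F=k\}$, where they are the fields of Lemma 3.1 with $b=\psi+k$. Suppose that $\|\psi\|_{C^1}\le1$. Slicing then gives, for open $G'\subset G$ and open intervals $I$ whose slices lie in $\mathcal Q$,
$$\int_IN_{\psi+k}(\chi_{E_k};G')\,dk\le c\int_{\{\xi\in G',\,F\in I\}}|\nu_E-\nu_F|\,dP. \tag{3.1}$$
If $V_0\Subset\mathcal Q$, the same holds for every $I\subset(0,\infty)$, after extension by zero.

**Lemma 3.2.** *Let $E$ be a subminimizer in $\mathcal Q$, and let $V_0\Subset\mathcal Q$. For almost every $k>0$,*
$$P(E;\{F>k\})\le\int_{E_k}|\mathfrak XF|\,d\xi,\qquad \int_{\{F>k\}}|\nu_E-\nu_F|^2\,dP\le2\int_{V_k}\mathcal H[\psi]. \tag{3.2}$$

*Proof.* Let $\phi_a$ vanish on $(-\infty,k]$, equal $1$ on $[k+a,\infty)$, and be linear in between. For almost every $k$,
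$$\int_E\phi_a'(F)|\mathfrak XF|\to\int_{E_k}|\mathfrak XF|\,d\xi\qquad\text{as }a\to0 .$$
The functions $(1-\phi_a(F))\chi_E$ converge to $\chi_{E\setminus V_k}$. By lower semicontinuity, in any $\mathcal O'$ with $V_0\Subset\mathcal O'\Subset\mathcal Q$,
$$P(E\setminus V_k)\le P(E;\{F\le k\})+\int_{E_k}|\mathfrak XF|\,d\xi .$$
Subminimality now gives the first inequality.

The divergence theorem on $E$, applied to the field $\phi_a(F)\nu_F$, gives in the limit
$$\int_{\{F>k\}}\langle\nu_E,\nu_F\rangle\,dP=\int_{E_k}|\mathfrak XF|\,d\xi-\int_{V_k}\mathcal H[\psi].$$
Subtracting this from the first inequality, we obtain the second. ∎

**Lemma 3.3.** *Suppose in addition that $\|\psi\|_{C^1}\le1$ and that $\mathcal H[\psi]\le\Lambda$ on $V_0$, where $\Lambda>0$. Then $|V_k|=0$ for*
$$k\ge c\Lambda^{1-\theta}|V_0|^\theta,\qquad \theta=\frac{2\gamma}{1+2\gamma}.$$

*Proof.* Let $\mu(k)=|E_k|$ and $v(k)=|V_k|=\int_k^\infty\mu$. For almost all $0<k<k'$, (3.2) gives
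$$\mu(k')\le|X_1\chi_E|(\{F>k\})\le P(E;\{F>k\})\le c\mu(k).$$
By Lemma 3.1, (3.1), the Cauchy–Schwarz inequality and (3.2),
$$v(k)\le c\mu(k)^\gamma\int_k^\infty\mu^{1-\gamma}\le c\mu(k)^{\gamma+1/2}\big(\Lambda v(k)\big)^{1/2}.$$
Thus $v\le c\Lambda(-v')^{1+2\gamma}$. This means that $(v^\theta)'\le-c^{-1}\Lambda^{\theta-1}$ as long as $v>0$, and the lemma follows. ∎

### 3.2. Harmonic approximation

We say that $E$ is *$\delta$-close to $p$ in $U_r$* if $\{s<p-\delta\}\subset E\subset\{s<p+\delta\}$ within $U_r\times(-1,1)$.

**Lemma 3.4.** *Fix $m\ge2$. Let $E^j$ be minimizers in $U_1\times(-1,1)$ that are $\delta_j$-close to $p_j\in\mathcal P_m$ in $U_1$. Suppose that*
$$\delta_j\to0,\qquad\|p_j\|\to0,\qquad\sup_{U_1}|H[p_j]|=o(\delta_j).$$
*Then there is a harmonic function $h$ on $U_1$, with $|h|\le1$, such that along a subsequence $E^j$ is $o(\delta_j)$-close to $p_j+\delta_jh$ in $U_{1/2}$.*

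*Proof.* By (2.2), for every fixed smooth $\zeta$ and fixed $C$,
$$\mathcal H[p_j+\delta_j\zeta]=\delta_j\big(\Delta_0\zeta+o(1)\big)\quad\text{on }\{|s-p_j|\le C\delta_j\}. \tag{3.3}$$
Let $\tilde E^j$ be the set $E^j$ written in the coordinates $(\xi,\sigma)$, where $\sigma=(s-p_j)/\delta_j$.

*Step 1: convergence in $L^1$.* Let $G'\Subset U_1$. We apply Lemma 3.2 with $\psi=p_j+\delta_j\zeta$, where $\zeta=-2$ on $G'$ and $\zeta=2$ near $\partial U_1$, and with some $k<\delta_j/2$. Let $\nu_j$ be the field $\nu_F$ for $F=s-p_j$. We obtain
$$P(E^j;G'\times(-1,1))\le C,\qquad\int_{G'\times(-1,1)}|\nu_{E^j}-\nu_j|^2\,dP\le C\delta_j^2 .$$
By (3.1),
$$\int_{-2}^2N_{p_j+\delta_j\sigma}\big(\chi_{\tilde E^j}(\cdot,\sigma);G'\big)\,d\sigma\le C .$$
The measure $\partial_\sigma\chi_{\tilde E^j}$ has bounded mass over $G'$. Its positive part has mass $O(\delta_j^2)$, because $|\nu_{E^j}-\nu_j|\ge1/2$ where the first component of $\nu_{E^j}$ is negative.

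We multiply by a cut-off function of $\xi$, and apply Lemma 3.1 and the Kolmogorov–Riesz theorem. A subsequence of $\tilde E^j$ converges in $L^1_{\rm loc}$. The limit has a characteristic function that is nonincreasing in $\sigma$. So it is a set $\{\sigma<h(\xi)\}$, with $|h|\le1$.

Let $h^*(\xi)$ and $h_*(\xi)$ be the largest and the smallest limit points of $\sigma_j$, over all sequences $(\xi_j,\sigma_j)\in\partial\tilde E^j$ with $\xi_j\to\xi$. These functions are upper and lower semicontinuous respectively, and $h_*\le h^*$.

*Step 2: $h^*=h_*=h$ at every Lebesgue point of $h$.* Let $|a|\le1$. Fix $\zeta\ge0$ that vanishes near $0$ and equals $3$ outside $U_{1/2}$. Lemma 3.3 with $\psi=p_j+\delta_j(a+\zeta)$ and $\Lambda=c\delta_j$ gives in the limit
$$h^*(0)\le a+c\Big(\int_{U_1}(h-a)^+\Big)^\theta. \tag{3.4}$$

Now fix $\xi_0\in U_1$ and a small $r$. Translate the point $(\xi_0,p_j(\xi_0))$ to the origin, and dilate by $1/r$. By (2.1), the new sets satisfy the hypotheses of the lemma with $\delta_j/r$ in place of $\delta_j$. Their limit function is $h(\xi_0\cdot(r\circ\xi))$. We apply (3.4) to them with $a=h(\xi_0)$ and let $r\to0$. At a Lebesgue point $\xi_0$, with respect to the balls of $\mathbb W$, we get $h^*(\xi_0)\le h(\xi_0)$. The same argument for the complements, rotated by $z\mapsto-z$, gives $h_*(\xi_0)\ge h(\xi_0)$.

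*Step 3: $h$ is harmonic.* Let $G\Subset U_1$. Let $\zeta$ be smooth near $\overline G$, with $\Delta_0\zeta<0$ on $\overline G$ and $h^*<\zeta$ on $\partial G$. Take $\psi=p_j+\delta_j\zeta$ with $j$ large. Then $V_0\Subset G\times(-1,1)$, and $\mathcal H[\psi]<0$ on $V_0$ by (3.3). So (3.2) forces $|V_0|=0$. Hence $h^*\le\zeta$ in $G$.

Taking for $\zeta$ a harmonic function plus a small positive multiple of $2-\xi_1^2$, we see that $h^*$ obeys comparison with harmonic functions. A bounded upper semicontinuous function with this property satisfies $\Delta_0h^*\ge0$ in distributions [BLU, Chapter 8]. Likewise $\Delta_0h_*\le0$.

By Step 2, $\Delta_0h=0$ in distributions, so $h$ is smooth [H]. Every point is then a Lebesgue point, and $h^*=h_*=h$ everywhere. This is the asserted uniform convergence. ∎

### 3.3. Proof of Theorem 3.1

Fix $m\ge2$. For $p\in\mathcal P_m$, let $\Theta(p)\in\mathcal P_{m-2}$ be the Taylor polynomial of $H[p]$ at $0$ of homogeneous degree $m-2$. We call $p$ *admissible* if $\Theta(p)=0$. Constants in this subsection may depend on $m$.

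**Lemma 3.5.** *There are $\lambda\in(0,1/2)$ and $\varepsilon'>0$ with the following property. Let $E$ be a minimizer in $U_1\times(-1,1)$ that is $\delta$-close in $U_1$ to an admissible $p$. Suppose that $\|p\|+\delta\le\varepsilon'$ and that $|H[p]|\le\varepsilon'\delta$ on $U_1$. Then $E$ is $\lambda^{m+1/2}\delta$-close in $U_\lambda$ to an admissible $p'$ with $\|p'-p\|\le c\delta$.*

*Proof.* Let $h$ be harmonic in $U_1$ with $|h|\le1$, and let $h_m\in\mathcal P_m$ be its Taylor polynomial at $0$. Then $h_m$ is harmonic, $\|h_m\|\le c$, and $|h-h_m|\le c\|\xi\|^{m+1}$. We fix $\lambda$ so that $c\lambda^{m+1}\le\frac12\lambda^{m+1/2}$.

If no $\varepsilon'$ works, we apply Lemma 3.4 to a sequence of counterexamples, and obtain such an $h$. By (2.2), the differential of $\Theta$ at $0$ is $\Delta_0:\mathcal P_m\to\mathcal P_{m-2}$. This map is onto, as one sees by successive integration in $\xi_1$. We have $\Theta(p_j+\delta_jh_m)=o(\delta_j)$. By the implicit function theorem, there is an admissible $p_j'=p_j+\delta_jh_m+o(\delta_j)$. It satisfies the conclusion for large $j$, a contradiction. ∎

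*Proof of Theorem 3.1.* First let $E$ be a minimizer in $U_1\times(-1,1)$, with $0\in\partial E$, that is $\varepsilon$-close to $p_0=0$ in $U_1$. Here $\varepsilon$ is small, depending on $m$. We construct admissible $p_j$, with $\|p_j\|\le c\varepsilon$, such that $E$ is $\varepsilon r^{m+1/2}$-close to $p_j$ in $U_r$ for $r=\lambda^j$.

Given $p_j$, we dilate by $1/r$. The new set is $\delta$-close in $U_1$ to $\hat p(\xi)=p_j(r\circ\xi)/r$, where $\delta=\varepsilon r^{m-1/2}$. We have $|p_j(0)|\le\varepsilon r^{m+1/2}$, and therefore $\|\hat p\|\le c\varepsilon$. Admissibility and (2.2) give $|H[p_j]|\le c\varepsilon^2\|\xi\|^{m-1}$. Hence
$$|H[\hat p]|\le c\varepsilon^2r^m\le c\varepsilon\delta .$$
Lemma 3.5 now provides $p_{j+1}$. The coefficients of degree $i$ change by at most $c\varepsilon r^{m+1/2-i}$. These changes are summable, which closes the induction.

The polynomials $p_j$ converge to some $p_\infty$, and
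$$|s-p_\infty(\xi)|\le c\varepsilon\|\xi\|^{m+1/2}\quad\text{for all }(\xi,s)\in\partial E .$$

Now let $E$ be $\varepsilon$-flat in $B_1(0)$. After a left translation and a fixed dilation, the above applies at every point of $\partial E$ near $0$. By (2.1), $\partial E$ is a graph $s=\varphi(\xi)$ near $0$. Moreover, at every point $\xi_0$ there is a polynomial, with coefficients bounded by $c\varepsilon$, that differs from $\varphi$ by at most $c\varepsilon|\xi-\xi_0|^{m/2+1/4}$. Here the norm is Euclidean. Campanato's characterization of Hölder spaces gives $\|\varphi\|_{C^l}\le c\varepsilon$ for $l\le m/2$.

We fix $\varepsilon_0$ by taking $m=4$. The resulting $C^2$ bound shows that $E$ is $cr$-flat in $B_r(y)$, in the direction $\nu_E(y)$, for all $y\in\partial E$ near $0$ and all small $r$. For any given $m$, we may therefore repeat the argument at $y$, after a rotation, at a scale that depends only on $m$ and $n$. This gives the bounds of all orders on a fixed neighborhood. Finally, $H[\varphi]=0$ is the Euler–Lagrange equation. ∎

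### 3.4. The regularity scale

For a minimizer $E$ in $\mathcal O$ and $x\in\partial E$, let
$$\rho(x)=\rho_E(x)=\sup\{r:\ B_r(x)\subset\mathcal O,\ E\text{ is }\varepsilon_0\text{-flat in }B_r(x)\},\qquad\sup\emptyset=0 .$$
We call $x$ *regular* if $\rho(x)>0$, and *singular* otherwise. By Theorem 3.1, the regular points are those near which $E$ is bounded by a smooth non-characteristic hypersurface.

**Lemma 3.6.** *There is $c_1\in(0,1)$ such that the following hold.*

1. *$\rho(y)\ge c_1\rho(x)$ for all $y\in\partial E\cap B_{c_1\rho(x)}(x)$.*
2. *If $E^j\to E$ as in (P1) and $\partial E^j\ni x_j\to x$, then*
$$c_1\rho_E(x)\le\liminf\rho_{E^j}(x_j)\le\limsup\rho_{E^j}(x_j)\le\rho_E(x).$$
*Near regular points of $E$, the boundaries converge smoothly.*
3. *The singular set is closed and has perimeter measure zero.*

*Proof.* By Theorem 3.1, $\varepsilon_0$-flatness in $B_r(x)$ implies $(cr'/r)$-flatness in $B_{r'}(y)$, when $r'/r$ and $d(x,y)/r$ are small. This gives part 1. Together with (P1), it gives the lower bound and the smooth convergence in part 2. The upper bound holds because flatness passes to limits. If $\rho_{E^j}(x_j)$ is unbounded, the first sentence shows that $E$ is a vertical half-space, so $\rho_E=\infty$. Part 3 follows from parts 1 and 2 and (P2). ∎

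**Lemma 3.7.** *Let $E$ be a minimizer near $x\in\partial E$. Suppose that near $x$ we have $E\subset E'$, where $E'$ is bounded by a smooth non-characteristic hypersurface through $x$. Then $x$ is regular.*

*Proof.* We blow up at $x$ and rotate. By Lemma 3.6, it suffices to consider a minimizer $E\subset\{s<0\}$ in $\mathbb H^n$ with $0\in\partial E$, and to prove that $E=\{s<0\}$ near $0$.

Apply Lemma 3.2 with $\psi=\delta\zeta$, where $\zeta=-2$ on $U_{1/2}$ and $\zeta=2$ near $\partial U_1$. On $S_\delta=U_{1/2}\times(-\delta,0)$ we obtain
$$\int_{S_\delta}|\nu_E-e_1|^2\,dP\le c\delta^2 .$$
The sets $S_\delta$ decrease to the empty set, so $P(E;S_\delta)\to0$. By (3.1) and the Cauchy–Schwarz inequality,
$$\int_{-\delta}^0N_s(\chi_E(\cdot,s);U_{1/2})\,ds=o(\delta).$$
Since $\partial_s\chi_E$ is a measure, $\chi_E(\cdot,s)$ has a limit in $L^1(U_{1/2})$ as $s\uparrow0$. This trace is annihilated by $\partial_{\xi_1}$ and by all $Z_i$. Hence it is identically $0$ or identically $1$.

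Put $E''=E$ in the first case, and $E''=\{s<0\}\setminus E$ in the second. In both cases $|E''\cap S_\delta|=o(\delta)$.

We claim that $E''$ is a subminimizer in $\mathcal Q=U_{1/2}\times(-1,1)$. Only the second case needs proof. Since $E''$ has zero trace, its perimeter does not charge $\{s=0\}$. Hence, with perimeters taken in $\mathcal Q$, for $V\subset E''$ with $V\Subset\mathcal Q$ we have
$$P(\{s<0\})+P(E'')\le P(E)\le P(E\cup V)\le P(\{s<0\})+P(E''\setminus V).$$
This proves the claim.

Now apply Lemma 3.3 to $E''$ with $\psi=\delta\zeta$. Here $\zeta\ge-1$, with $\zeta=-1$ near $0$ and $\zeta=1$ near $\partial U_{1/2}$. We have $\Lambda=c\delta$ and $|V_0|=o(\delta)$. So $E''$ is null in a neighborhood of $0$. The first case then contradicts $0\in\partial E$, and the second is the desired conclusion. ∎

## 4. Lipschitz continuity of the gradient

We now turn to monotone minimizers. In the first subsection we study the vertical component of the normal. The second subsection contains the main lemma, and the third the proof of Theorem 1.1.

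### 4.1. The equation for the vertical derivative

Near a regular point write $E=\{F<0\}$ with a smooth defining function $F$, and put
$$\alpha=\frac{TF}{|\mathfrak XF|}\quad\text{on }\partial E .$$
The product $\alpha\rho$ is invariant under similarities. If $E$ is monotone, then $\alpha\ge0$. On a smooth graph $t=u(z)$ we have $\alpha=1/|\mathcal Du|$. On an intrinsic graph $s=\varphi(\xi)$ we have $\alpha=-\varphi_\tau/\sqrt{1+|\nabla^\varphi\varphi|^2}$.

Let $a_i(q)=q_i/\sqrt{1+|q|^2}$ and $a_{ij}=\partial a_i/\partial q_j$, both evaluated at $q=\nabla^\varphi\varphi$. The linearization of (2.3) at $\varphi$ is
$$L_\varphi f=\sum_{i,j}\nabla_i^\varphi\big(a_{ij}(\nabla_j^\varphi f+\delta_{j1}\varphi_\tau f)\big)+(\partial_\tau a_1)f .$$
We call a smooth function $w$ on the regular set a *Jacobi field* if
$$L_\varphi\Big(w\sqrt{1+|\nabla^\varphi\varphi|^2}\Big)=0$$
whenever a similarity represents a piece of $\partial E$ as an intrinsic graph $\varphi$. Differentiating $H[\varphi]=0$ in $\tau$ shows that $\alpha$ is a Jacobi field.

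If $E=E_0\times\mathbb R$ and $w$ does not depend on $t$, then the left-hand side above is $\Delta w+|\mathrm{II}|^2w$. This is the Euclidean Jacobi operator of $\partial E_0$, with $\mathrm{II}$ the second fundamental form.

The matrix $(a_{ij})$ is positive definite. The fields $\nabla_i^\varphi$, together with the commutator $\partial_\tau$, form a frame of determinant $\pm1$. Hence the Harnack inequality and the interior estimates for Hörmander operators apply [H, B, J, CDG]. Their constants depend only on bounds for finitely many derivatives of $\varphi$. We record what this gives.

**Lemma 4.1.** *In the situation of Theorem 3.1, every nonnegative Jacobi field satisfies*
$$\|w\|_{C^l(U_{c_0/2})}\le c(n,l)\inf_{U_{c_0/2}}w .$$
*Consequently, let $E^j\to E$ as in (P1), and let $w_j\ge0$ be Jacobi fields of $E^j$ with $w_j(x_j)=1$, where $x_j$ tends to a regular point $x$ of $E$. Then a subsequence of $w_j$ converges smoothly to a positive Jacobi field, on the component of the regular set that contains $x$.*

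**Lemma 4.2.** *Let $E$ be a monotone minimizer in $\Omega\times\mathbb R$, and let $x$ be a regular point with $\alpha(x)=0$. Then $\partial E$ contains the vertical line through $x$. If $\Omega=\mathbb R^{2n}$, then $E$ is a cylinder $E_0\times\mathbb R$.*

*Proof.* Let $I$ be the set of those $t$ for which $(z_x,t)$ is a regular point with $\alpha=0$. By Lemma 4.1, $\alpha$ vanishes identically near such a point, so $\partial E$ is vertical there. Thus $I$ is open.

Suppose that a component of $I$ has a finite upper endpoint $t_1$. Then $y=(z_x,t_1)\in\partial E$. For small $a>0$, the set $E+aT$ contains $E$, and near $y$ it is bounded by a smooth vertical hypersurface through $y$. By Lemma 3.7, $y$ is regular. By continuity, $\alpha(y)=0$, a contradiction. A lower endpoint is excluded in the same way, by applying Lemma 3.7 to the complement of $E$. Hence $I=\mathbb R$.

Let $\Omega=\mathbb R^{2n}$. The monotone limits of $E+aT$ as $a\to\pm\infty$ are minimizing cylinders $E_0^\pm\times\mathbb R$, and
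$$E_0^-\times\mathbb R\subset E\subset E_0^+\times\mathbb R .$$
By (P1), both of their boundaries contain the vertical line through $x$. So $E_0^-=E_0^+$ by (E2). ∎

### 4.2. Main Lemma

We first show that a positive Jacobi field on a non-flat cylinder decays faster than $1/|z|$. The field is allowed to depend on $t$.

**Lemma 4.3.** *Let $E=E_0\times\mathbb R$ be a nontrivial minimizer in $\mathbb H^n$ that is not a half-space. There is no positive Jacobi field $w$ such that, for some $K,c_2>0$,*
$$w(y)\ge\frac{c_2}{1+|z_y|}\quad\text{whenever }\rho(y)\ge K. \tag{4.1}$$

*Proof.* Suppose that there is one. By (E1), $d=2n-1\ge7$.

*Step 1: reduction to a cone.* The family of minimizing cones $C\subset\mathbb R^{2n}$ is compact, and each of them has regular points. By Lemma 3.6, there is $\kappa_1>0$ such that each $C$ has a point $z_*\in\partial C$ with $|z_*|=1$ and $\rho_{C\times\mathbb R}(z_*,0)\ge\kappa_1$. Put $\kappa=c_1\kappa_1/2$ and
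$$\Gamma=\{y\in\partial E:\rho(y)\ge\kappa|z_y|\}.$$
Considering a tangent cone at infinity, we see that $|z_y|$ is unbounded on $\Gamma$. By (4.1), the number
$$m_j=\inf\{|z_y|\,w(y):y\in\Gamma,\ |z_y|\ge j\}$$
is positive for large $j$. Choose $y_j\in\Gamma$ with $r_j=|z_{y_j}|\ge j$ and $r_jw(y_j)\le2m_j$.

We translate $y_j$ vertically to height $0$, dilate by $1/r_j$, and divide $w$ by $w(y_j)$. Along a subsequence, the sets converge to $C\times\mathbb R$, where $C$ is a minimizing cone and not a half-space. The points $y_j$ converge to a regular point. By Lemma 4.1 and (E1), the functions converge to a positive Jacobi field $w_\infty$ on the whole regular set.

For $r>1$ and $t\in\mathbb R$, the point $(rz_*,t)$ is a limit of rescaled points of $\Gamma\cap\{|z|\ge j\}$, by Lemma 3.6. Hence $w_\infty(rz_*,t)\ge1/(2r)$.

Let $\Sigma$ be the regular part of $\partial C\cap\mathbb S^{2n-1}$. The cylinder $C\times\mathbb R$ is invariant under dilations and vertical translations. So Harnack's inequality gives, for every $\Sigma'\Subset\Sigma$, a constant $c'>0$ with
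$$w_\infty(r\omega,t)\ge c'/r\qquad\text{for all }r>1,\ \omega\in\Sigma',\ t\in\mathbb R. \tag{4.2}$$

*Step 2: a subsolution.* There are a smooth domain $\Sigma'\Subset\Sigma$ and a function $\phi>0$ on $\Sigma'$, vanishing on $\partial\Sigma'$, such that
$$\Delta_\Sigma\phi+|\mathrm{II}|^2\phi=\mu\phi,\qquad\mu>d-2. \tag{4.3}$$
This follows from [Ss, Zhu], and a proof is included in the Appendix. On $\partial C$ we have
$$(\Delta+|\mathrm{II}|^2)(r^{-\beta}\phi)=q(\beta)r^{-\beta-2}\phi,\qquad q(\beta)=\beta^2-(d-2)\beta+\mu .$$
Let $\beta_1=1+\frac1{2d}$ and $\beta_2=1+\frac1d$. Since $d\ge7$ and $\mu>d-2$, we have $q(\beta_1)>q(\beta_2)>0$. Therefore the function
$$h=(r^{-\beta_1}-r^{-\beta_2})\phi(\omega)$$
is positive and satisfies $(\Delta+|\mathrm{II}|^2)h>0$ on $\{r>1,\ \omega\in\Sigma'\}$.

By (4.2), the quotient $h/w_\infty$ tends to zero at the boundary of this region and as $r\to\infty$, uniformly in $t$. So its supremum $m$ is finite and positive. It is approached along points $(z_j,t_j)$ with $z_j$ tending to an interior point $\bar z$.

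Translate by $-t_j$ and use Lemma 4.1. We obtain a Jacobi field $\bar w\ge h/m$, with equality at $(\bar z,0)$. At this interior minimum, the Jacobi operator of $\bar w-h/m$ is nonnegative. But it equals $-(\Delta+|\mathrm{II}|^2)h/m<0$. This contradiction proves the lemma. ∎

The next lemma is the key to Theorem 1.1. It moves a small value of $\alpha\rho$ to a larger scale without any loss.

**Lemma 4.4.** *There are $\eta>0$ and $R\ge1$, depending only on $n$, with the following property. Let $E$ be a monotone minimizer in $\Omega\times\mathbb R$, and let $x$ be a regular point with*
$$\mathbb D_{R\rho(x)}(z_x)\subset\Omega,\qquad0<\alpha(x)\rho(x)\le\eta .$$
*Then there is a regular point $y$ such that*
$$|z_y-z_x|\le R\rho(x),\qquad\rho(y)\ge2\rho(x),\qquad\alpha(y)\rho(y)\le\alpha(x)\rho(x).$$

*Proof.* Suppose that the statement fails for $\eta=1/j$ and $R=j$, for every $j$. After similarities, we have monotone minimizers $E^j$ in domains containing $\mathbb D_j(0)\times\mathbb R$. They satisfy $\rho_j(0)=1$ and $0<\alpha_j(0)\le1/j$, and
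$$\alpha_j(y)\rho_j(y)>\alpha_j(0)\quad\text{whenever }|z_y|\le j\text{ and }\rho_j(y)\ge2. \tag{4.4}$$

A subsequence converges to a monotone minimizer $E$ in $\mathbb H^n$. By Lemma 3.6, we have $1\le\rho_E(0)\le1/c_1$ and $\alpha(0)=0$. By Lemma 4.2, $E=E_0\times\mathbb R$. It is not a half-space, since $\rho_E(0)$ is finite. The function $\rho_E$ does not depend on $t$, so part 1 of Lemma 3.6 gives
$$\rho_E(y)\le c(1+|z_y|).$$

By (E1), the regular set of $E$ is connected. By Lemma 4.1, a subsequence of $\alpha_j/\alpha_j(0)$ converges on it to a positive Jacobi field $w$.

Let $y\in\partial E$ with $\rho_E(y)\ge3/c_1$, and let $\partial E^j\ni y_j\to y$. Then $\rho_j(y_j)\ge2$ for large $j$, and $\limsup\rho_j(y_j)\le\rho_E(y)$. So (4.4) yields $w(y)\rho_E(y)\ge1$. Thus $w$ satisfies (4.1), contrary to Lemma 4.3. ∎

### 4.3. Proof of Theorem 1.1

By (P3), $u$ is locally bounded. We replace $u$ by
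$$r^{-2}\big(u(z_0+rz)-\tfrac12\langle Jz_0,z_0+rz\rangle\big)$$
and subtract a constant. So we may assume that $z_0=0$, $r=1$ and $|u|\le M$ on $\mathbb D_2=\mathbb D_2(0)$. Let $E=E_u$, regarded as a minimizer in $\mathbb D_2\times\mathbb R$. Then $\rho\le2$. Since $\partial E$ contains no vertical line, Lemma 4.2 shows that $\alpha>0$ at every regular point.

*Step 1: a lower bound for $\alpha\rho$.* We claim that there is $c_3=c_3(n,M)>0$ such that
$$\alpha(x)\rho(x)\ge c_3\quad\text{for all regular }x\text{ with }|z_x|\le1. \tag{4.5}$$

Let $r_*=1/(16R)$. First consider the points $y$ with $|z_y|\le3/2$ and $\rho(y)\ge r_*$. At these points $\alpha(y)\ge c_4(n,M)>0$. Otherwise, (P1) and Lemma 3.6 would produce a monotone minimizer in $\mathbb D_2\times\mathbb R$, with boundary in $\{|t|\le M\}$, that has a regular point with $\alpha=0$. This is excluded by Lemma 4.2.

Now let $x_0=x$ be regular, with $|z_x|\le1$ and $\alpha(x)\rho(x)\le\eta$. As long as $\rho(x_j)<r_*$, Lemma 4.4 gives a next point $x_{j+1}$. The scales at least double at each step. So the total horizontal displacement is at most $2Rr_*=1/8$, and the lemma stays applicable. The process stops at a point $y$ with $|z_y|\le3/2$ and $\rho(y)\ge r_*$. Then
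$$\alpha(x)\rho(x)\ge\alpha(y)\rho(y)\ge c_4r_* .$$
This proves (4.5), with $c_3=\min(\eta,c_4r_*)$.

*Step 2: the Hessian at regular points.* Since $\alpha>0$, near a regular point $\partial E$ is a smooth graph over the $z$ variables. As $E$ is a subgraph, this is the graph of $u$. So the regular points over $\mathbb D_1$ project onto an open set $G$ on which $u$ is smooth. By (4.5),
$$0<|\mathcal Du(z)|\le c_3^{-1}\rho(z,u(z))\quad\text{for }z\in G. \tag{4.6}$$

The norm of $D^2u$ is invariant under similarities. To estimate it at a point of $G$, we may therefore assume that the point is the origin, that $\rho(0)=1$, and that we are in the situation of Theorem 3.1. At the origin, (4.5) and Lemma 4.1 give
$$|\varphi_\tau|\ge c_3,\qquad|D\varphi_\tau|\le c|\varphi_\tau| .$$
We have $u=v-\frac12s\xi_1$, where $v(s,\xi_1,\xi')$ is defined by $\varphi(\xi_1,\xi',v)=s$. One differentiation gives $|Dv|\le c/c_3$. A second gives, for $i,k$ among the variables $(s,\xi_1,\xi')$,
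$$-\varphi_\tau v_{ik}=\varphi_{ik}+\varphi_{i\tau}v_k+\varphi_{k\tau}v_i+\varphi_{\tau\tau}v_iv_k .$$
Hence
$$|D^2u|\le c(1+c_3^{-2})\quad\text{on }G. \tag{4.7}$$

*Step 3: the singular points.* All points of $\partial E$ over $\mathbb D_1\setminus G$ are singular. By (P3) and Lemma 3.6, $|\mathcal Du|(\mathbb D_1\setminus G)=0$. So the measure $\mathcal Du$ has a density $W$, which is smooth on $G$ and zero off $G$.

Let $z_j\in G$ tend to a point of $\mathbb D_1\setminus G$. Every limit point of $(z_j,u(z_j))$ is singular, so $\rho(z_j,u(z_j))\to0$ by Lemma 3.6. By (4.6), $W(z_j)\to0$. Thus $W$ is continuous on $\mathbb D_1$, it vanishes off $G$, and by (4.7) its derivative is bounded on $G$. Integrating along segments, we find that $W$ is Lipschitz with the same bound.

Therefore $Du=W+\frac12Jz$ is Lipschitz, and (1.3) follows from (4.6) and (4.7). The characteristic set in $\mathbb D_1$ is $\mathbb D_1\setminus G$. At almost every point of this set $DW=0$, whereas the antisymmetric part of $DW$ equals $-J/2$ almost everywhere. So the set has measure zero. ∎

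## 5. The Dirichlet problem

In this section we deduce Corollary 1.1 and Theorem 1.2.

### 5.1. Proof of Corollary 1.1

A minimizer of $I_g$ is a local minimizer, so Theorem 1.1 applies. For the uniqueness we adapt the argument of [CHMY, CHY].

Let $u_1,u_2$ be minimizers, and put $f=u_2-u_1$. By convexity, $|\mathcal Du_1+\mathcal Du_2|=|\mathcal Du_1|+|\mathcal Du_2|$ in $\Omega$, so the two vectors are parallel. In terms of the locally Lipschitz form $\vartheta=\langle\mathcal Du_1,dz\rangle$, this says that $\vartheta\wedge df=0$. Taking the exterior derivative, we get
$$\Big(\sum_{i=1}^n dz_i\wedge dz_{n+i}\Big)\wedge df=0 .$$
Since $n\ge2$, this implies $df=0$. ∎

### 5.2. Proof of Theorem 1.2

Let $\Omega=\mathbb D_1(0)$ and $g_a=\frac a2\langle z',z''\rangle$ for $0\le a\le1$. The functions $g_0$ and $g_1$ minimize $I_{g_0}$ and $I_{g_1}$ respectively. Indeed, they are calibrated by the divergence-free unit fields $-Jz/|z|$ and $(z''/|z''|,0)$.

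The first of these fields is tangent to $\partial\Omega$. Testing with it shows that truncation at the levels $\pm1$ does not increase $I_{g_a}$. So $I_{g_a}$ has a minimizer $u_a$ with $|u_a|\le1$.

By Corollary 1.1, the gradient $Du_a$ is uniquely determined. Since $g_a$ is even, $u_a(-z)$ is also a minimizer. Hence $Du_a$ is odd, and $Du_a(0)=0$. By (1.3), the lower semicontinuity in (P3) and uniqueness, $Du_a$ depends continuously on $a$, locally uniformly in $\Omega$.

Suppose that the Hessians $D^2u_a$ had a common modulus of continuity near $0$. Then $S_a=D^2u_a(0)$ would be continuous in $a$, with $S_0=0$ and $S_1\ne0$.

As $r\to0$, the functions $r^{-2}(u_a(rz)-u_a(0))$ converge in $C^2$ to $\frac12\langle S_az,z\rangle$. This polynomial therefore solves (1.2) wherever $\zeta=(S_a-\frac12J)z\ne0$. That is,
$$(\operatorname{tr}S_a)|\zeta|^2=\langle S_a\zeta,\zeta\rangle .$$
If $S_a$ is small, then $S_a-\frac12J$ is invertible, so $\zeta$ is arbitrary. It follows that $S_a=(\operatorname{tr}S_a)\,\mathrm{Id}$, and hence $S_a=0$. Thus the set $\{a:S_a=0\}$ is open and closed in $[0,1]$. It contains $0$ but not $1$, which is impossible. ∎

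## 6. Appendix

*Proof of Lemma 3.1.* Write $N=N_b(f;G)$. The flow of $Z_i$ preserves Lebesgue measure, so
$$\|f\circ\exp(aZ_i)-f\|_{L^1}\le|a|N .$$
This flow moves $U_1$ off itself in time $2$, and hence $\|f\|_{L^1}\le cN$.

The translation by $a$ in $\tau$ is a commutator of four such flows of time $\sqrt{|a|}$. So the mollification $f_\kappa$ of $f$ in the variable $\tau$, at a scale $\kappa\le1$, satisfies
$$\|f-f_\kappa\|_{L^1}\le c\sqrt\kappa\,N,\qquad\|\partial_\tau f_\kappa\|_{L^1}\le cN/\kappa .$$
Each of the other coordinate derivatives of $f$ has the form
$$\lambda-\partial_\tau(b'f)+(\partial_\tau b')f,$$
where $\lambda$ is a measure of mass at most $N$, and $|b'|+|\partial_\tau b'|\le4$ on $G$. Hence the Euclidean total variation of $f_\kappa$ is at most $cN/\kappa$. Therefore
$$\|f(\cdot+e)-f\|_{L^1}\le c\big(\sqrt\kappa+|e|/\kappa\big)N .$$
For $|e|\le1$ we take $\kappa=|e|^{2/3}$. For $|e|>1$ we use $\|f\|_{L^1}\le cN$.

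Finally, let $f=\chi_S$, and average over $e$ in a Euclidean ball of measure $2|S|$. The average of $f(\cdot+e)$ is at most $1/2$. So $|S|/2\le c|S|^{1/(6n)}N$. ∎

*Proof of (4.3).* The hypersurface $\Sigma\subset\mathbb S^{2n-1}$ is minimal and has dimension $d-1$. By (E1) it is connected and not totally geodesic. Simons' inequality [Ss] reads, in the weak sense,
$$|\mathrm{II}|\,\Delta_\Sigma|\mathrm{II}|+|\mathrm{II}|^4\ge(d-1)|\mathrm{II}|^2 .$$
Let $\zeta$ be Lipschitz with compact support in $\Sigma$, and put $f=\zeta|\mathrm{II}|$. Integration by parts gives
$$\int_\Sigma\big(|\nabla f|^2-|\mathrm{II}|^2f^2\big)\le\int_\Sigma|\mathrm{II}|^2|\nabla\zeta|^2-(d-1)\int_\Sigma f^2. \tag{6.1}$$

By the stability of $C$, the integral of $|\mathrm{II}|^2$ over the part of $\Sigma$ in a ball of radius $r$ is at most $cr^{d-3}$. The singular set of $\partial C\cap\mathbb S^{2n-1}$ is compact and has dimension at most $d-8$. So it can be covered by finitely many balls with $\sum r_i^{d-5}$ arbitrarily small.

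Let $\zeta$ be the minimum of the standard cut-off functions that vanish on these balls and equal $1$ outside their doubles. The first term on the right of (6.1) is then at most $c\sum r_i^{d-5}$, while $\int f^2$ stays bounded away from zero. Thus the Rayleigh quotient of $f$ for the operator $-\Delta_\Sigma-|\mathrm{II}|^2$ can be made less than $-(d-2)$.

We take a smooth connected domain $\Sigma'\Subset\Sigma$ that contains the support of $f$. If there is no singular set, we take $\Sigma'=\Sigma$. The first Dirichlet eigenfunction $\phi$ of $\Sigma'$ satisfies (4.3). ∎
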